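\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cI}{{\mathcal{I}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\eps}{{\varepsilon}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\artanh}{artanh}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

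\begin{document}

\title[The optimal spacetime bound for the radial cubic NLS]
{The optimal spacetime bound for the defocusing cubic nonlinear Schr\"odinger equation in two dimensions with radial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every spherically symmetric $L^2_x(\R^2)$ solution to $iu_t+\Delta u=|u|^2u$ obeys
$\iint |u|^4\,dx\,dt\leq C M^{3/2}$, where $M$ is its mass, and that this is the true order of growth as $M\to\infty$.
The same bound holds for solutions of any definite angular momentum, with $C$ independent of the angular momentum.

The proof uses no compactness argument.  It replaces frequency projections by the Weyl function of the
completely integrable one-dimensional equation.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the initial-value problem for the defocusing cubic nonlinear Schr\"odinger equation (NLS)
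\begin{equation}\label{nls}
iu_t+\Delta u=|u|^2u
\end{equation}
in the plane, with data in $L^2_x(\R^2)$.  The rescaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves the equation,
as well as the \emph{mass} and the \emph{scattering size}
$$
M(u):=\int_{\R^2}|u(t,x)|^2\,dx,\qquad S(u):=\iint|u(t,x)|^4\,dx\,dt,
$$
the second integral being taken over the whole lifespan of $u$.  We ask how large $S(u)$ can be for a given $M(u)$.

\subsection{The scattering size}

We begin by fixing the class of solutions.

\begin{definition}[Solution, degree]
A \emph{solution} to \eqref{nls} on a time interval is a function that lies in $C^0_tL^2_x\cap L^4_{t,x}$ on each compact
subinterval and obeys the Duhamel formula.  A function has \emph{degree} $n\in\Z$ if, in polar coordinates $(r,\vartheta)$, it is
$e^{in\vartheta}$ times a function independent of $\vartheta$.  Thus degree zero means spherical symmetry.
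\end{definition}

The following classical facts are all that we need from the well-posedness theory.

\begin{theorem}[Local theory, \cite{caz,cw,hnt}]\label{local}
Each $u_0\in L^2_x(\R^2)$ launches a unique maximal-lifespan solution $u$, whose mass is conserved.  Moreover:
\begin{itemize}
\item If $S(u)<\infty$, then $u$ is global and scatters in both time directions.
\item If $u_0^{(k)}\to u_0$ in $L^2_x$, then the corresponding solutions converge to $u$ in $L^4_{t,x}$ on every compact
subinterval of the lifespan of $u$.
\item If $M(u)$ is sufficiently small, then $S(u)\lesssim M(u)^2$.
\item If $u_0$ has degree $n$, then so does $u(t)$.
\item If $u_0$ is Schwartz, then $u$ is global and is a smooth function of $t$ with values in the Schwartz class.
\end{itemize}
\end{theorem}

For large data, the basic result is

\begin{theorem}[Scattering, \cite{ktv,dodson}]\label{known}
Every maximal-lifespan solution to \eqref{nls} obeys $S(u)\leq C(M(u))$ for some finite function $C$.
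\end{theorem}

The spherically symmetric case is due to Killip, Tao, and Visan \cite{ktv}, who also treated the focusing equation below the mass
of the ground state.  Dodson \cite{dodson-f,dodson} removed the symmetry assumption from both statements.  These proofs argue by
contradiction from a minimal counterexample and give no estimate for $C$.  Recently Wang \cite{wang} found a direct proof that
$S(u)<\infty$; his theorem asserts no rate of growth either.

The best function $C$ was studied by Duyckaerts, Merle, and Roudenko \cite{dmr}, who computed the first two terms of its expansion
as $M\to0$.  We know of no published upper bound for it as $M\to\infty$, even under spherical symmetry.

\subsection{Main result}

Let $\cS_n(M)$ denote the supremum of $S(u)$ over all maximal-lifespan solutions to \eqref{nls} of degree $n$ and mass $M$.
We determine $\cS_0$ up to absolute constants.

\begin{theorem}\label{main}
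There is an absolute constant $C$ such that for all $M>0$,
\begin{equation}\label{E:main}
C^{-1}\frac{M^2}{\sqrt{1+M}}\leq \cS_0(M)\leq\sup_{n\in\Z}\cS_n(M)\leq C\frac{M^2}{\sqrt{1+M}}.
\end{equation}
Moreover, $\liminf_{M\to\infty}M^{-3/2}\cS_n(M)\geq\sqrt{2\pi}/3$ for each $n\in\Z$.
\end{theorem}

For the free evolution the corresponding supremum is a multiple of $M^2$.  Thus at large mass, the nonlinear flow obeys a better
Strichartz inequality than the linear one.  The power $M^{3/2}$ is also the one obeyed by the density of $M$ orthonormal free
waves; see \cite{flls}.

\begin{corollary}[Other norms; the semiclassical equation]\label{cor}
Let $n\in\Z$.
\begin{itemize}
\item[(i)] If $4\leq p\leq\infty$ and $\frac1p+\frac1r=\frac12$, then solutions to \eqref{nls} of degree $n$ and mass $M$ obey
$\|u\|_{L^p_tL^r_x}\lesssim M^{1/2}(1+M)^{-1/(2p)}$.  For every $M$, this is attained up to a constant by a spherically symmetric solution.
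\item[(ii)] Solutions of degree $n$ to $i\hbar\psi_t+\hbar^2\Delta\psi=|\psi|^2\psi$ obey $S(\psi)\lesssim M(\psi)^{3/2}$,
uniformly in $\hbar>0$.
\end{itemize}
\end{corollary}

\begin{remarks}
1. We do not use Theorem~\ref{known}.  In particular, we obtain a new proof of the defocusing case of the main theorem of \cite{ktv}.

2. The symmetry, the cubic power, and the defocusing sign are all essential to the argument.  We have not been able to decide whether
$S(u)\lesssim M(u)^{3/2}$ holds without symmetry, nor whether $\sqrt{2\pi}/3$ is the asymptotically best constant.
\end{remarks}

\subsection{Outline of the proof}

A lump of large mass $M$ and radius $r$ has amplitude $M^{1/2}/r$, and its own pressure drives it apart at a speed of the same order.
It therefore lasts for a time $r^2M^{-1/2}$ and contributes $M^{3/2}$ to $S(u)$.  The virial identity makes this lower bound rigorous.

For the upper bound, let us say that a wave at radius $r$ has \emph{level} $A$ if the larger of its frequency and its amplitude is $A/r$.
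The virial functional, truncated at level $A$, has size $AM$.  So we would like to truncate at $A\sim M^{1/2}$.  The difficulty
is that a thin shell of mass $M$ is strongly nonlinear at all levels up to $A\sim M$.  At the level we need, the error made by a
Fourier truncation is too large, and a power series of corrections need not converge.

Away from the origin, however, the radial equation is a perturbation of the one-dimensional cubic NLS, which is completely
integrable \cite{zs}.  We use the Weyl function of its Lax operator as a nonlinear low-pass filter.  This function takes values in the
unit disk, and in Section~\ref{S:weyl} we use the hyperbolic metric to estimate it with no smallness hypothesis.

In Section~\ref{S:virial} we build a truncated virial functional from the transmission coefficient.  It yields a local smoothing estimate,
and it yields $S(u)\lesssim AM$ provided that little of $u$ lies above level $A$.  The transmission coefficient was used as a source of
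low-regularity conservation laws in \cite{kvz,kt}, and the associated local conservation laws were used to prove local smoothing in \cite{hkv}.
The quadratic part of our functional is a monotone function of the generator of dilations, in the spirit of \cite{soffer}.

In Section~\ref{S:mor} we prove an interaction Morawetz inequality for the filtered mass and momentum.  Such inequalities originate in
\cite{ckstt}; for the one-dimensional case see \cite{cgt,pv}.  The closest precedent is the work of Ifrim and Tataru \cite{it}, who localize the
one-dimensional inequality to frequency windows and add quartic corrections to the densities.  Our densities contain the corrections of all
orders, and the resulting integrand is nonnegative at every amplitude.

These two estimates bound the contribution of each dyadic level, but with no decay in the level.  In Section~\ref{S:shell} we obtain decay
by exploiting analyticity in the spectral parameter.  Theorem~\ref{main} and Corollary~\ref{cor} are deduced in Section~\ref{S:end}.

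\section{Notation and the Weyl function}\label{S:weyl}

\subsection{Some notation}

The constants implicit in $\lesssim$ and $\sim$ are absolute.  Constants in qualitative decay statements such as $O(e^{-|y|})$ may depend on anything.
The Fourier transform is normalised to be unitary.

Throughout Sections~\ref{S:weyl}--\ref{S:shell}, $u=\sqrt2\,e^{in\vartheta}v(t,r)$ is a Schwartz solution of degree $n$, so that
\begin{equation}\label{radial}
iv_t+v_{rr}+\tfrac1rv_r-\tfrac{n^2}{r^2}v=2|v|^2v.
\end{equation}
We fix a compact time interval $I$ and set
$$
M:=\max\Bigl\{16,\int_0^\infty|v|^2\,r\,dr\Bigr\},\qquad S:=\int_I\int_0^\infty|v|^4\,r\,dr\,dt<\infty.
$$
Our goal is $S\lesssim M^{3/2}$, so \emph{we assume that $S\geq M^{3/2}$}.  We also set
$$
\Lambda:=M^{1/2},\qquad A_0:=\max\{\Lambda,|n|\}\geq4,\qquad X:=M+S/A_0,
$$
and note that
\begin{equation}\label{X}
X\leq 2S/\Lambda\qquad\text{and}\qquad M^2\leq MX\leq2\Lambda S.
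\end{equation}

\subsection{The Weyl function}

Let $\Omega$ be $\R$ or $[1,\infty)$, and let $q=O(e^{-|x|})$ be a smooth function on $\Omega$.  The spectral parameter is always written
$\kappa=B+i\beta$ with $B>0$.  We define
$$
(2\kappa\mp\partial)^{-1}\phi(x):=\int_0^\infty e^{-2\kappa\sigma}\phi(x\pm\sigma)\,d\sigma,
$$
the lower sign being used only on $\R$.  By Minkowski's inequality, these operators have norm at most $B^{-1}$ on $L^p(\Omega,e^{cx}dx)$
when $|c|\leq2\leq B$.

The \emph{Weyl function} of $q$ is the solution of
\begin{equation}\label{ric}
m'=2\kappa m-q+\bar qm^2,\qquad m(+\infty)=0,
\end{equation}
or equivalently, of
\begin{equation}\label{ric int}
m=(2\kappa-\partial)^{-1}(q-\bar qm^2).
\end{equation}
The linearization of \eqref{ric} is governed by $\cL:=\partial-2\kappa-2\bar qm$.  We write
$$
a:=|m|^2,\quad s:=\frac{|m|}{1-a},\quad \mu:=\frac a{1-a},\quad \Phi:=\bar qm=R+iP,\quad D:=2B\mu-R,
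$$
with $R$ and $P$ real.  Where $|m|<1$, we have $|m|\leq s$ and $\mu\leq s^2$, and
\begin{equation}\label{ids}
\mu|q|^2=(1+\mu)|\Phi|^2,\qquad a'=2(1-a)D,\qquad \bigl(\log(1+\mu)\bigr)'=2D.
\end{equation}

\begin{lemma}[Basic estimates]\label{L:weyl}
The Weyl function exists on all of $\Omega$ and is unique.  It obeys $|m|<1$, is holomorphic in $\kappa$, and depends smoothly on $q\in L^1$.
It decays exponentially, and $m=O(e^{-|x|})$ if $B\geq1$.  Furthermore:
\begin{itemize}
\item[(i)] If $p\in\{2,4\}$ and $c<p$, then $(2B-|c|)\|s\|_{L^p(e^{cx}dx)}\leq\|q\|_{L^p(e^{cx}dx)}$.
\item[(ii)] Let $\Omega=[1,\infty)$, $B\geq1$, and $1<p<\infty$.  If $\zeta$ is the solution of $\cL\zeta=G$ that vanishes at $+\infty$,
where $G=O(e^{-x})$, then
$$
B\|(1+\mu)\zeta\|_{L^p(e^{-x}dx)}\leq\bigl\|(1+2\mu)^{1/p}G\bigr\|_{L^p(e^{-x}dx)}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
Near $+\infty$, we solve \eqref{ric int} by contraction mapping.  As long as $|m|<1$, the function $\alpha:=\artanh|m|$ is locally Lipschitz.
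It obeys $s=\frac12\sinh(2\alpha)\geq\alpha$ and, by \eqref{ric},
\begin{equation}\label{hyp}
\alpha'\geq2Bs-|q|\quad\text{almost everywhere.}
\end{equation}
Hence $\alpha\leq(2B-\partial)^{-1}|q|$.  So $m$ stays away from the unit circle, extends to $\Omega$, and decays as claimed.
The dependence on $\kappa$ and $q$ follows from the implicit function theorem and standard ODE theory.

For (i), let $H(\alpha):=\int_0^\alpha(\frac12\sinh2\sigma)^{p-1}\,d\sigma$, so that $0\leq H(\alpha)\leq s^p$.  By \eqref{hyp},
$$
\bigl(H(\alpha)e^{cx}\bigr)'\geq\bigl[(2B-|c|)s^p-|q|s^{p-1}\bigr]e^{cx}.
$$
The integral of the left-hand side over any half-line $[x_0,\infty)$ is nonpositive.  Now use H\"older's inequality and let $x_0\to\inf\Omega$.

For (ii), let $\nu:=(1+\mu)|\zeta|$ and $\gamma:=1+2\mu$.  By \eqref{ids},
$$
\nu'\geq(2B+2R+2D)\nu-(1+\mu)|G|\geq2B\gamma\nu-\gamma|G|.
$$
Multiplying by $\nu^{p-1}e^{-x}$ and integrating gives $(2B-1)\int\gamma\nu^pe^{-x}\leq\int\gamma|G|\nu^{p-1}e^{-x}$.
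The claim follows from H\"older's inequality and $\gamma\geq1$.
\end{proof}

In particular, if $B\geq2$, $|c|\leq2$, $p$ is as in (i), and norms are taken with respect to $e^{cx}dx$, then \eqref{ric int} gives
\begin{equation}\label{basic}
\|s\|_p\leq B^{-1}\|q\|_p\qquad\text{and}\qquad\|m-(2\kappa-\partial)^{-1}q\|_{4/3}\leq B^{-3}\|q\|_4^3.
\end{equation}

\section{A truncated virial identity}\label{S:virial}

In this section we use the variable $y=\log r$, and we put $w:=rv$ and $\omega:=e^{-2y}$.  The symbol $\|\cdot\|_p$ denotes the norm in
$L^p(I\times\R,\omega\,dt\,dy)$.  Then $\int|w|^2\,dy\leq M$ and $\|w\|_4^4=S$.  Our aim is

\begin{proposition}[Truncated virial estimates]\label{P:virial}
{\rm(i)} For all $A\geq A_0$,
\begin{equation}\label{smoothing}
\int_I\int_\R\frac A{A^2+k^2}\bigl(|\widehat{v_y}(t,k)|^2+|\widehat{nv}(t,k)|^2\bigr)\,dk\,dt\lesssim X,
\end{equation}
where the Fourier transform is taken in $y$.

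{\rm(ii)} There is an absolute constant $\eps\in(0,1)$ with the following property.  If $A\geq A_0/\eps$ and $w=w_1+w_2$, with $w_1$ smooth and
\begin{equation}\label{split}
\|w_1\|_\infty\leq\eps A,\qquad\|\partial_yw_1\|_4\leq\eps AS^{1/4},\qquad\|w_2\|_4\leq\eps S^{1/4},
\end{equation}
then $S\lesssim AM$.
\end{proposition}

Equation \eqref{radial} reads $iw_t=N:=N_0+2\omega|w|^2w$, where
$$
N_0:=-e^{-y}(v_{yy}-n^2v)=-(\omega w_y)_y+(n^2-1)\omega w.
$$
Since $u$ is Schwartz, $v$ is bounded, while $w$, $w_y$, $N_0$, $v_y$, and $nv$ are all $O(e^{-|y|})$.
Let $m$ be the Weyl function of $w(t,\cdot)$ on $\R$, and let
$$
\cA(\kappa,t):=\int_\R\bar wm\,dy.
$$
Up to sign, this is the logarithm of the transmission coefficient.  The truncated virial functional is $\int_A^\infty\Im\cA\,d\kappa$.

\begin{lemma}[Size of the functional]\label{L:size}
For each $t$, we have $\int_0^\infty|\Im\cA(\kappa,t)|\,d\kappa\leq\frac\pi4M$.
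\end{lemma}

\begin{proof}
The function $\cA$ is holomorphic in $\Re\kappa>0$.  By \eqref{ids}, $\Re\cA=2B\int\mu\geq0$, and by Lemma~\ref{L:weyl}(i), $|\cA|\leq M/(2B)$.
The Herglotz representation theorem thus gives $\cA=\int(2\kappa-ik)^{-1}\,d\sigma(k)$ for a positive measure with $\sigma(\R)\leq M$.
Finally, $\int_0^\infty|k|(4\kappa^2+k^2)^{-1}\,d\kappa\leq\frac\pi4$.
\end{proof}

For the rest of this section, $\kappa\geq A_0$ is real.  Let $\tilde m$ solve
$$
-\tilde m_y=2\kappa\tilde m-\bar w+w\tilde m^2,\qquad\tilde m(-\infty)=0.
$$
After the reflection $y\mapsto-y$, this is the Weyl function of $\bar w$, so Lemma~\ref{L:weyl} applies to it.  Define
$$
\theta:=\frac{m\tilde m}{1+m\tilde m},\quad g:=(1-\theta)m,\quad\tilde g:=(1-\theta)\tilde m,\quad
h:=w-2\kappa m,\quad\tilde h:=\bar w-2\kappa\tilde m.
$$
The first three functions are essentially the entries of the diagonal Green's function used in \cite{hkv}.
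Let $m_0:=(2\kappa-\partial)^{-1}w$ and $\tilde m_0:=(2\kappa+\partial)^{-1}\bar w$, and let $h_0:=w-2\kappa m_0$ and $\tilde h_0:=\bar w-2\kappa\tilde m_0$.

\begin{lemma}[Time derivative]\label{L:dA}
We have
\begin{align*}
-i\partial_t\cA&=\int_\R\Bigl[\frac1{2\kappa-1-ik}-\frac1{2\kappa+1-ik}\Bigr]\bigl(|\widehat{v_y}|^2+|\widehat{nv}|^2\bigr)\,dk\\
&\quad+2\int_\R(J-J_0)\,\omega\,dy,
\end{align*}
where $J:=\theta|w|^2-(1-\theta)h\tilde h+(n^2-1)\theta$ and $J_0:=-h_0\tilde h_0+(n^2-1)m_0\tilde m_0$.
\end{lemma}

\begin{proof}
The equations for $m$ and $\tilde m$ give
\begin{equation}\label{green}
g_y=2\kappa g-(1-2\theta)w,\qquad\tilde g_y=-2\kappa\tilde g+(1-2\theta)\bar w,\qquad\theta_y=g\bar w-\tilde gw.
\end{equation}
As $\theta=m\tilde g$ and $\cL m_t=-w_t+\bar w_tm^2$, it follows that $(\tilde gm_t)_y=\bar wm_t-\tilde gw_t+\theta m\bar w_t$.  Therefore
$$
\partial_t\cA=\int(g\bar w_t+\tilde gw_t)\,dy=i\int(g\bar N-\tilde gN)\,dy.
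$$
Expanding $h\tilde h$ shows that $J=2\kappa(g\bar w+\tilde gw)-(1-2\theta)|w|^2+(n^2-1-4\kappa^2)\theta$.  So by \eqref{green},
$$
J_y=g_y\bar w_y-\tilde g_yw_y+(2|w|^2+n^2-1)(g\bar w-\tilde gw),
$$
which is to say that
$$
g\bar N-\tilde gN=\omega J_y-\partial_y\bigl[\omega(g\bar w_y-\tilde gw_y)\bigr].
$$
The terms of this identity that are quadratic in $w$ give the same identity with $(g,\tilde g,N,J)$ replaced by $(m_0,\tilde m_0,N_0,J_0)$.
We subtract the two and integrate by parts.  There are no boundary terms, because $g-m_0$ and $\tilde g-\tilde m_0$ are $O(e^{-3|y|})$ and
$J-J_0=O(e^{-4|y|})$.  Thus
$$
-i\partial_t\cA=\int(m_0\bar N_0-\tilde m_0N_0)\,dy+2\int(J-J_0)\,\omega\,dy.
$$
To evaluate the first integral, note that $e^{-y}m_0=(2\kappa-1-\partial)^{-1}v$ and $e^{-y}\tilde m_0=(2\kappa+1+\partial)^{-1}\bar v$,
integrate by parts once, and use Plancherel's theorem.
\end{proof}

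\begin{lemma}[The nonlinear term]\label{L:J}
Let
$$
\epsilon(\kappa):=S^{-1/4}\bigl(\|wm\|_4+\|w\tilde m\|_4+\|h_0\|_4+\|\tilde h_0\|_4\bigr).
$$
Then $\epsilon(\kappa)\lesssim1$ and
$$
\Bigl\|J-J_0-\frac{|w|^4}{4\kappa^2}\Bigr\|_1\lesssim\Bigl(\epsilon(\kappa)+\frac{A_0^2}{\kappa^2}\Bigr)\frac S{\kappa^2}.
$$
\end{lemma}

\begin{proof}
The first claim is clear.  As $|1+m\tilde m|\geq(1-|m|^2)(1-|\tilde m|^2)$, \eqref{basic} gives $\|\theta\|_2\leq\kappa^{-2}S^{1/2}$.
From \eqref{basic} and $h-h_0=2\kappa(2\kappa-\partial)^{-1}(\bar wm^2)$ we get
$$
\|h-h_0\|_{4/3}\lesssim\kappa^{-2}S^{3/4}\qquad\text{and}\qquad\|h\|_4\lesssim\epsilon(\kappa)S^{1/4},
$$
and likewise for $\tilde h$.  Using $\theta=m\tilde m-\theta m\tilde m$, we write
\begin{align*}
J-J_0&=\frac{(w-h)(\bar w-\tilde h)|w|^2}{4\kappa^2}-\theta m\tilde m|w|^2+\theta h\tilde h-(h\tilde h-h_0\tilde h_0)\\
&\quad+(n^2-1)(m\tilde m-m_0\tilde m_0-\theta m\tilde m).
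\end{align*}
By H\"older's inequality, the first line differs from $|w|^4/(4\kappa^2)$ by a function of $L^1$ norm $\lesssim\epsilon(\kappa)\kappa^{-2}S$.
By \eqref{basic}, the second line has $L^1$ norm $\lesssim A_0^2\kappa^{-4}S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:virial}]
Take real parts in Lemma~\ref{L:dA} and integrate over $t\in I$ and $\kappa\geq A$.  The multiplier becomes
$$
\frac12\int_{2A-1}^{2A+1}\frac{\sigma\,d\sigma}{\sigma^2+k^2}\sim\frac A{A^2+k^2}.
$$
Hence Lemmas~\ref{L:size} and~\ref{L:J} yield
\begin{equation}\label{master}
\text{LHS\eqref{smoothing}}+\frac SA\lesssim M+\frac SA\Bigl(\sup_{\kappa\geq A}\epsilon(\kappa)+\frac{A_0^2}{A^2}\Bigr).
\end{equation}
This proves (i).  Under the hypotheses of (ii), for $\kappa\geq A$ we have
\begin{gather*}
\|wm\|_4\leq\eps A\|m\|_4+\|w_2\|_4\lesssim\eps S^{1/4},\\
\|h_0\|_4\lesssim\kappa^{-1}\|\partial_yw_1\|_4+\|w_2\|_4\lesssim\eps S^{1/4},
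\end{gather*}
and likewise for $\tilde m$ and $\tilde h_0$.  So for $\eps$ small, the last term in \eqref{master} can be absorbed into the left-hand side.
\end{proof}

\section{An interaction Morawetz inequality}\label{S:mor}

We now work on one dyadic annulus at a time.  For $\lambda\in2^\Z$, let
$$
q=q_\lambda(t,x):=\lambda v(\lambda^2t,\lambda x),\qquad t\in I_\lambda:=\lambda^{-2}I,\quad x\in[1,\infty).
$$
This function solves \eqref{radial} with $x$ in place of $r$.  In this section and the next, $m$, $\mu$, $\Phi$, and so on refer to the Weyl
function of $q_\lambda(t,\cdot)$, and $\|\cdot\|_p$ is the norm in $L^p([1,\infty),e^{-x}dx)$ at a fixed time.  Note that these norms
increase with $p$.  We suppress $\lambda$ and write
$$
\langle F\rangle:=\sum_\lambda\int_{I_\lambda}\int_2^8F\,dx\,dt,\qquad\text{so that}\quad\langle|q|^4\rangle\sim S.
$$

The quantity we will control is
$$
\cM(\kappa):=B^3\langle\cE\rangle,\qquad\text{where}\quad\cE:=(4+2\mu)D^2+\mu|\Phi|^2.
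$$
Since $R+D=2B\mu$, we have
\begin{equation}\label{coercive}
\cE\geq\mu(D^2+R^2)\geq2B^2\mu^3.
\end{equation}
Given $A=KB$ with $K\geq2$, let $\E$ denote the average over the line $\kappa=B+i\beta$ with respect to the Poisson measure of the point $A$, that is,
$$
\frac1\pi\,\frac{(A-B)\,d\beta}{(A-B)^2+\beta^2}.
$$
Let $\E'$ denote the part of this average coming from $|\beta|\leq K^4A$.

\begin{proposition}[Interaction Morawetz]\label{P:mor}
For real $A\geq A_0$,
\begin{equation}\label{mor real}
\cM(A)\lesssim\Lambda S.
\end{equation}
If $A=KB$ with $K\geq2$ and $B\geq A_0$, then
\begin{equation}\label{mor avg}
\E'\cM\lesssim\Lambda S\Bigl[K^{-1/2}+K^6\Bigl(\frac1\Lambda+\frac{A_0}A\Bigr)\Bigr].
\end{equation}
\end{proposition}

The gain in \eqref{mor avg} reflects the fact that a typical frequency window of width $B$ holds only a fraction $1/K$ of the mass.
For the rest of the section we assume $B\geq A_0$ and write $\Theta:=|\kappa|/B$ and $f:=(2\kappa-\partial)^{-1}q$.

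\begin{lemma}[Summing over annuli]\label{L:sum}
We have $\sum_\lambda\|q_\lambda(\lambda^{-2}t)\|_2^2\lesssim M$ for each $t$, and
\begin{equation}\label{sum1}
\sum_\lambda\int_{I_\lambda}\|q\|_4^4\,dt\lesssim S,\qquad\sum_\lambda\int_{I_\lambda}\|nq\|_2^2\,dt\lesssim A_0X.
\end{equation}
Moreover, $\mathcal F(\kappa):=\sum_\lambda\int_{I_\lambda}\|f_x\|_2^2\,dt$ obeys
\begin{equation}\label{sum2}
\mathcal F(B)\lesssim\frac XB\qquad\text{and}\qquad\int_{-H}^H\mathcal F(B+i\beta)\,d\beta\lesssim\frac{HX}B\quad\text{for all }H\geq B.
\end{equation}
\end{lemma}

\begin{proof}
The first two claims follow by changing variables, since $\sum_{\lambda\leq r}\frac r\lambda e^{-r/\lambda}\lesssim1$.
For the same reason, if $\phi_\lambda(t,x):=\lambda\phi(\lambda^2t,\lambda x)$, then
\begin{equation}\label{transfer}
\sum_\lambda\int_{I_\lambda}\|\partial_x^j\phi_\lambda\|_2^2\,dt\lesssim\int_I\int_\R|\partial_y^j\phi|^2\,dy\,dt\qquad\text{for }j=0,1.
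\end{equation}
As $(k^2+n^2)/(k^2+A_0^2)\geq n^2/A_0^2$, the third claim follows from \eqref{smoothing} with $A=A_0$.

Next, split $v=H(H-\partial_y)^{-1}v-(H-\partial_y)^{-1}v_y$ and correspondingly $q=q^{(1)}+q^{(2)}$.  By \eqref{transfer} and \eqref{smoothing} with $A=H$,
$$
\sum_\lambda\int_{I_\lambda}\bigl(\|q^{(1)}_x\|_2^2+H^2\|q^{(2)}\|_2^2\bigr)\,dt\lesssim HX.
$$
We have $f_x=(2\kappa-\partial)^{-1}q^{(1)}_x+2\kappa(2\kappa-\partial)^{-1}q^{(2)}-q^{(2)}$.  Taking $H=B$ gives the first bound in \eqref{sum2}.
The second follows from Plancherel's theorem in $\beta$:
\[
\int_\R\|(2\kappa-\partial)^{-1}\phi\|_2^2\,d\beta=\pi\int_0^\infty e^{-4B\sigma}\|\phi(\cdot+\sigma)\|_2^2\,d\sigma\lesssim B^{-1}\|\phi\|_2^2.\qedhere
\]
\end{proof}

We regard $B^2\mu$ and $BP$ as the filtered densities of mass and momentum.  Their currents are given by
$$
j:=4\beta\mu+2(1+\mu)P,\qquad T:=R_x+2|q|^2-4\Re(\kappa\Phi)-\Re(\Phi^2).
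$$

\begin{lemma}[Almost conservation laws]\label{L:cons}
We have
$$
\mu_t+j_x+\tfrac1xj=E_\mu\qquad\text{and}\qquad P_t+T_x+\tfrac1xT=E_P,
$$
where
\begin{equation}\label{errors}
B^2\|E_\mu\|_1+B\|E_P\|_1\lesssim\Theta B^{-1}\|q\|_4^4+\Theta\|q\|_2^2+B^{-1}\|nq\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{ric} we obtain $\cL m_t=-q_t+\bar q_tm^2$, as well as
$$
\cL m=-q-\bar qm^2,\qquad\cL m_x=-q_x+\bar q_xm^2,\qquad\cL(m^2)=2m(\kappa m-q).
$$
Consequently, the functions
$$
Z:=i\bigl(2\kappa m_x-q_x-\bar q_xm^2-2|q|^2m\bigr),\qquad z:=m_x-2\bar qm^2=2\kappa m-q-\bar qm^2
$$
obey
\begin{align*}
\cL Z&=-i(q_{xx}-2|q|^2q)-i(\bar q_{xx}-2|q|^2\bar q)m^2,\\
\cL z&=-q_x-\bar q_xm^2-4\bar qm(\kappa m-q).
\end{align*}
(The first formula says that $m_t=Z$ for the one-dimensional equation.)  Comparing with \eqref{radial}, we find
\begin{equation}\label{mt}
m_t=Z+\tfrac ixz-\tfrac{in^2}{x^2}m+\zeta_1+\zeta_2,
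\end{equation}
where $\zeta_1$ and $\zeta_2$ vanish at $+\infty$ and solve
$$
\cL\zeta_1=\tfrac{4i}x\bar qm(\kappa m-q),\qquad\cL\zeta_2=\tfrac i{x^2}z-\tfrac{2in^2}{x^3}m.
$$
As $(1+2\mu)|m|\leq2s$ and $(1+2\mu)^{1/2}\leq1+2s$, Lemma~\ref{L:weyl}(ii) and \eqref{basic} give
\begin{equation}\label{zeta}
\begin{aligned}
B\|(1+\mu)\zeta_1\|_{4/3}&\lesssim\Theta B^{-1}\|q\|_4^3,\\
B\|(1+\mu)\zeta_2\|_2&\lesssim(\Theta+n^2B^{-1})\|q\|_2+B^{-1}\|q\|_4^2.
\end{aligned}
\end{equation}

To compute $\mu_t=2(1-a)^{-2}\Re(\bar mm_t)$, note that by \eqref{ric},
$$
\bar mm_x=\tfrac12a_x+i\bigl(2\beta a+(1+a)P\bigr),\qquad\bar q_xm=\Phi_x-2\kappa\Phi+|q|^2-\Phi^2.
$$
Together with $a_x=4Ba-2(1-a)R$, these give
\begin{align*}
2\Re(\bar mZ)&=-4\Im(\kappa\bar mm_x)-2(1-a)\Im(\bar q_xm)\\
&=-4\beta a_x-2(1-a)P_x-2Pa_x=-(1-a)^2j_x,\\
2\Re(i\bar mz)&=-4\beta a-2(1-a)P=-(1-a)^2(j+4\beta\mu^2).
\end{align*}
So the first law holds with
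$$
E_\mu=-\tfrac{4\beta}x\mu^2+2(1+\mu)^2\Re\bigl(\bar m(\zeta_1+\zeta_2)\bigr).
$$

Next, let $\Psi:=2\kappa\Phi-\bar q_xm-|q|^2$, so that $T=-\Re\Psi$.  By \eqref{ric},
$$
\bar qZ-i(\bar q_{xx}-2|q|^2\bar q)m=i\Psi_x\qquad\text{and}\qquad\bar qz-\bar q_xm=\Psi-\Phi^2.
$$
Hence \eqref{radial} and \eqref{mt} give $\Phi_t=i\Psi_x+\frac ix(\Psi-\Phi^2)+\bar q(\zeta_1+\zeta_2)$.  The imaginary part is the second law, with
$$
E_P=-\tfrac1x\Re(\Phi^2)+\Im\bigl(\bar q(\zeta_1+\zeta_2)\bigr).
$$
Since $(1+\mu)|m|=s$, the bound \eqref{errors} follows from \eqref{basic}, \eqref{zeta}, and H\"older's inequality.
\end{proof}

\begin{lemma}[A single annulus]\label{L:one}
For each $\lambda$,
\begin{align*}
B^3\int_{I_\lambda}\int_2^8\cE\,dx\,dt&\lesssim\sum_{t\in\partial I_\lambda}MB^2\|\mu(t)\|_1+\frac{MB^2}{|\kappa|}\int_{I_\lambda}\|f_x\|_2^2\,dt\\
&\quad+\int_{I_\lambda}\Bigl[\Theta\Bigl(1+\frac MB\Bigr)\|q\|_4^4+\frac MB\|nq\|_2^2\Bigr]\,dt.
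\end{align*}
\end{lemma}

\begin{proof}
Call a term \emph{acceptable} if it is bounded by a constant times $B^{-3}$ times the last integrand.  We will repeatedly use
\begin{equation}\label{L1}
B^2\|\mu\|_1+B\|\Phi\|_1\lesssim\|q\|_2^2\lesssim M\qquad\text{and}\qquad\|q\|_2\leq\|q\|_4.
\end{equation}
Fix a real $\chi\in C^\infty_c((1,9))$ with $\chi=1$ on $[2,8]$, and define
\begin{align*}
\cI(t)&:=\iint\sgn(x-x')\chi(x)\chi(x')P(x)\mu(x')\,dx\,dx',\\
\cC(\phi,\psi)&:=\iint\sgn(x-x')\bigl(\chi_x-\tfrac1x\chi\bigr)(x)\,\chi(x')\phi(x)\psi(x')\,dx\,dx'.
\end{align*}
Then $B^3|\cI|\lesssim MB^2\|\mu\|_1$.  We also have
\begin{equation}\label{C}
|\cC(\phi,\psi)|\lesssim\|\phi\|_1\|\psi\|_1\qquad\text{and}\qquad|\cC(\phi_x,\psi)|\lesssim\|\phi\|_2\|\psi\|_2,
\end{equation}
the latter by an integration by parts.  By Lemma~\ref{L:cons} and \eqref{L1},
\begin{equation}\label{dI}
\partial_t\cI=2\int\chi^2(T\mu-jP)\,dx+\cC(T,\mu)-\cC(j,P)+\text{acceptable terms}.
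\end{equation}

The first term produces $\cE$.  Indeed, by \eqref{ids},
\begin{align*}
T\mu-jP&=\mu R_x-2RD+\mu|\Phi|^2\\
&=(\mu R)_x-(4+2\mu)RD+\mu|\Phi|^2=\bigl(\mu R-B\,\Gamma(\mu)\bigr)_x+\cE,
\end{align*}
where $\Gamma(\mu):=\int_0^\mu\frac{(4+2\sigma)\sigma}{1+\sigma}\,d\sigma\leq2\mu^2$.  As $\|\mu R-B\,\Gamma(\mu)\|_1\lesssim B^{-3}\|q\|_4^4$,
the total derivative makes an acceptable contribution.

In the terms involving $\cC$, we replace each density by its quadratic part.  By \eqref{basic} and $f_x=2\kappa f-q$,
\begin{align*}
B^4\bigl\|\mu-|f|^2\bigr\|_1+B^3\|P-\Im(\bar qf)\|_1&\lesssim\|q\|_4^4,\\
B^3\|j-2\Im(\bar ff_x)\|_1+B^2\|T-R_x+2\Re(\bar qf_x)\|_1&\lesssim\Theta\|q\|_4^4.
\end{align*}
Moreover, $\|f_x\|_2\lesssim\Theta\|q\|_2$, and $\cC(R_x,\mu)$ is acceptable by \eqref{C}.  So up to acceptable terms,
$\cC(T,\mu)-\cC(j,P)$ equals $-2\cC_0(q)$, where
$$
\cC_0(\phi):=\cC\bigl(\Re(\bar\phi f_x),|f|^2\bigr)+\cC\bigl(\Im(\bar ff_x),\Im(\bar\phi f)\bigr).
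$$
This functional is real-linear in $\phi$ and obeys $|\cC_0(\phi)|\lesssim\|\phi\|_2\|f_x\|_2\|f\|_2^2$.  Also, $\cC_0(if)=0$, while
$\cC_0(2Bf)=B\,\cC((|f|^2)_x,|f|^2)$ is acceptable.  Since $q=2Bf+2i\beta f-f_x$, we conclude that up to an acceptable term,
$$
|\cC_0(q)|\lesssim\min\{\|q\|_2,\|f_x\|_2\}\,\|f_x\|_2\|f\|_2^2.
$$
We estimate one factor $\|f\|_2$ by $B^{-1}\|q\|_2$ and the other by $|\kappa|^{-1}\max\{\|q\|_2,\|f_x\|_2\}$.  The right-hand side is then
$\lesssim M(B|\kappa|)^{-1}\|f_x\|_2^2$.  The lemma follows by integrating \eqref{dI} over $I_\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:mor}]
We sum Lemma~\ref{L:one} over $\lambda$.  By \eqref{sum1} and \eqref{X},
$$
\cM(\kappa)\lesssim M\sum_\lambda\sum_{t\in\partial I_\lambda}B^2\|\mu\|_1+\frac{MB^2}{|\kappa|}\mathcal F(\kappa)
+\Theta\Lambda S\Bigl(\frac1\Lambda+\frac{A_0}B\Bigr).
$$
For $\kappa=A$, the first two terms are $\lesssim M^2+MX$ by \eqref{L1} and Lemma~\ref{L:sum}.  This proves \eqref{mor real}.

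We turn to \eqref{mor avg}.  On the support of $\E'$ we have $\Theta\leq2K^5$, which takes care of the third term.
The Poisson measure has density $\lesssim A^{-1}$.  So, splitting into dyadic ranges of $|\kappa|$ and using \eqref{sum2}, we see that the
second term contributes $\lesssim MXK^{-1}\log K$.

For the first term, \eqref{ids} and an integration by parts give $\int_1^\infty De^{-x}\,dx\leq\frac12\|\mu\|_1$, and hence
$B\|\mu\|_1\leq\int_1^\infty Re^{-x}\,dx$.  Now $R$ is harmonic in $\kappa$ and bounded by $|q|$, so $\E R$ is its value at $\kappa=A$.
Therefore $\E B^2\|\mu\|_1\leq K^{-1}\|q\|_2^2$, and the first term contributes $\lesssim M^2/K$.  By \eqref{X}, this proves \eqref{mor avg}.
\end{proof}

\section{Thin shells are negligible}\label{S:shell}

For real $A\geq A_0$, a subscript $A$ will indicate that $\kappa=A$.  The function $F_A:=2Am_A$ is the part of $q$ below level $A$.
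We now show that it accounts for nearly all of $S$ once $A\gg A_0$.

\begin{proposition}[Decay in the level]\label{P:shell}
If $A\geq2^{21}A_0$, then
$$
\langle|q-F_A|^4\rangle\lesssim(A_0/A)^{1/84}S.
$$
\end{proposition}

We write $\delta:=A_0/A$, $\rho:=|q|^2$, $\eta:=4B^2\mu$, and $d:=2BD$.  Thus $2BR=\eta-d$ and $|F_A|^2\leq\eta_A$.
By \eqref{basic} and \eqref{sum1}, whenever $B\geq A_0$ we have the crude bound
\begin{equation}\label{crude}
\langle\eta^2+d^2+B^2\mu|\Phi|^2\rangle\lesssim S.
\end{equation}
The definition of $\cM$ and \eqref{coercive} give
\begin{equation}\label{fine}
\langle d^2+B^2\mu|\Phi|^2\rangle\lesssim B^{-1}\cM(\kappa)\qquad\text{and}\qquad\langle\eta^3\rangle\lesssim B\cM(\kappa).
\end{equation}
In particular, $\langle d_A^2\rangle\lesssim\delta S$ by \eqref{mor real}.  Lastly, for $\kappa=A$ we have
$q-F_A=-f_x+2A(2A-\partial)^{-1}(\bar qm^2)$ and $\|qm^2\|_2\leq A^{-1}\|q\|_4^2$.  So Lemma~\ref{L:sum} and \eqref{X} yield
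\begin{equation}\label{L2}
\langle|q-F_A|^2\rangle\lesssim\frac XA+\frac S{A^2}\lesssim\frac S{\Lambda A}.
\end{equation}

The estimate \eqref{L2} is effective where $\rho\ll\Lambda A$, and the bound on $\langle\eta_A^3\rangle$ is effective where $\rho\gg\Lambda A$.
The next lemma makes these two ranges overlap.

\begin{lemma}[Large densities]\label{L:dense}
Let $2^{21}A_0\leq A\leq2\Lambda^4$ and $\tau_A:=\delta^{1/84}\Lambda A$.  Then
$$
\bigl\langle1_{\{\rho>\tau_A\}}\,\rho\,\eta_A\bigr\rangle\lesssim\delta^{1/84}S.
$$
\end{lemma}

\begin{proof}
Let $K:=\delta^{-1/21}\geq2$ and $B:=A/K\geq A_0$, so that $\tau_A=K^{-1/4}\Lambda A$.  As $A\leq2\Lambda^4$, we have
$\Lambda^{-1}\lesssim\delta^{1/3}=K^{-7}$.  Thus \eqref{mor avg} becomes
\begin{equation}\label{gain}
\E'\cM\lesssim K^{-1/2}\Lambda S.
\end{equation}

Fix $\lambda$, $t$, and $x$.  Then $\Phi$ is a bounded holomorphic function of $\kappa$, and so $\E\Phi=\Phi_A$ and $\E(\Phi^2)=\Phi_A^2$.
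The real part of the first identity reads $K\E(\eta-d)=\eta_A-d_A$, whence
\begin{equation}\label{mean1}
\eta_A\leq K\E\eta+K\E|d|+|d_A|.
\end{equation}
The second identity gives $\E|\Phi|^2\leq2\E(R^2)+|\Phi_A|^2$.  As $\rho\eta=4B^2(1+\mu)|\Phi|^2$ by \eqref{ids}, we deduce
\begin{equation}\label{mean2}
\rho\,\E\eta\leq4\E(\eta^2)+4\E\bigl(d^2+B^2\mu|\Phi|^2\bigr)+K^{-2}\rho\,\eta_A.
\end{equation}
Suppose $\rho>\tau_A$.  We insert \eqref{mean1} into the last term of \eqref{mean2}.  In the first term, for $|\beta|\leq K^4A$, we use
$4\eta^2\leq\frac14\rho\eta+16\eta^3/\rho$.  This produces at most $\frac34\rho\,\E\eta$ on the right-hand side, which we absorb.
Using \eqref{mean1} once more, we arrive at
\begin{equation}\label{pointwise}
\rho\,\eta_A\lesssim K\tau_A^{-1}\E'(\eta^3)+KY,
\end{equation}
where
$$
Y:=(\E-\E')(\eta^2)+\E\bigl(d^2+B^2\mu|\Phi|^2\bigr)+\rho\bigl(\E|d|+|d_A|\bigr).
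$$

The set $|\beta|>K^4A$ has Poisson measure $\lesssim K^{-4}$.  We use \eqref{crude} on this set, and \eqref{fine} and \eqref{gain} off it.
This shows that the first two terms of $Y$ contribute $\lesssim(K^{-4}+K\delta)S\lesssim K^{-4}S$ to $\langle Y\rangle$.
By Cauchy--Schwarz, the third then contributes $\lesssim K^{-2}S$.  Finally, by \eqref{fine} and \eqref{gain},
$$
K\tau_A^{-1}\langle\E'(\eta^3)\rangle\lesssim K\tau_A^{-1}BK^{-1/2}\Lambda S=K^{-1/4}S.
$$
As $K^{-1/4}=\delta^{1/84}$, the lemma follows from \eqref{pointwise}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:shell}]
Let $G:=F_{2A}-F_A$.  By \eqref{L2}, $\langle|G|^2\rangle\lesssim S/(\Lambda A)$, and $F_{2^kA}\to q$ almost everywhere as $k\to\infty$.
So by Fatou's lemma and the triangle inequality, it suffices to prove
\begin{equation}\label{dyadic}
\langle|G|^4\rangle\lesssim\delta^{1/84}S\qquad\text{for all }A\geq2^{21}A_0.
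\end{equation}

\medskip

{\bf Case I:} $A\leq\Lambda^4$.
From $|F_A|^2\leq\eta_A=2AR_A+d_A\leq|q||F_A|+|d_A|$ we get $|F_A|^2\leq\rho+2|d_A|$.  Hence $|G|^2\lesssim\rho+|d_A|+|d_{2A}|$, and so
$$
|G|^4\lesssim\tau_{2A}|G|^2+1_{\{\rho>\tau_{2A}\}}\,\rho\,(\eta_A+\eta_{2A})+d_A^2+d_{2A}^2.
$$
As $\tau_A\leq\tau_{2A}\leq2\tau_A$, \eqref{dyadic} follows from Lemma~\ref{L:dense}.

\medskip

{\bf Case II:} $A>\Lambda^4$.
Here mass conservation provides the gain.  Let $\varrho:=|F_A|^2+|F_{2A}|^2$.  By \eqref{basic}, $\int_2^8\varrho\,dx\lesssim M$.
By \eqref{ids} and \eqref{mor real},
$$
\langle\varrho_x^2\rangle\lesssim A^4\langle D_A^2+D_{2A}^2\rangle\lesssim A\Lambda S.
$$
Divide $[2,8]$ into equal intervals of length $\ell\sim A^{-2/3}$, and let $\varrho^\sharp(x)$ be the integral of $|\varrho_x|$ over the
interval containing $x$.  Then $|G|^2\lesssim\varrho\lesssim M/\ell+\varrho^\sharp$, and therefore
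$$
\langle|G|^4\rangle\lesssim\frac M\ell\langle|G|^2\rangle+\ell^2\langle\varrho_x^2\rangle\lesssim\Lambda A^{-1/3}S\leq A^{-1/12}S.
$$
As $A^{-1}\leq\delta$, this proves \eqref{dyadic}.
\end{proof}

\section{Proof of the main result}\label{S:end}

\subsection{The upper bound}

We first show that $S\lesssim M^{3/2}$ in the setting of Section~\ref{S:weyl}.  Let $A:=C_1A_0$, where $C_1\geq2^{21}$ is an absolute constant.

Choose a nonnegative $\varphi\in C_c^\infty((2,8))$ with $\sum_\lambda\varphi(r/\lambda)=1$ for all $r>0$, and set
$$
w_1(t,y):=\sum_\lambda\bigl[x\varphi(x)F_A(\lambda^{-2}t,x)\bigr]_{x=e^y/\lambda},
$$
where in each summand $F_A$ is formed from $q_\lambda$.  The same formula with $q_\lambda$ in place of $F_A$ gives $w$.
We have $|F_A|\leq2A$ and, by \eqref{ric}, $|\partial_xF_A|\leq2A(|F_A|+2|q|)$.  In the rescaled variables, the measure $\omega\,dt\,dy$
becomes $x^{-3}\,dt\,dx$.  So in the norms of Section~\ref{S:virial}, \eqref{crude} and Proposition~\ref{P:shell} give
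$$
\|w_1\|_\infty\lesssim A,\qquad\|\partial_yw_1\|_4\lesssim AS^{1/4},\qquad\|w-w_1\|_4^4\lesssim C_1^{-1/84}S.
$$
Fix $C_1$ so large that $\|w-w_1\|_4\leq\frac\eps2S^{1/4}$.  Then \eqref{split} holds with $A$ replaced by a large absolute multiple of $A$.
Proposition~\ref{P:virial}(ii) therefore yields
\begin{equation}\label{small n}
S\lesssim A_0M.
\end{equation}
This is the desired bound if $|n|\lesssim\Lambda$, and in particular for spherically symmetric solutions.

Now suppose $|n|\geq\Lambda$, so that $A_0=|n|$.  By \eqref{basic} and \eqref{sum1}, $\langle|F_A|^2\rangle\lesssim X/A_0$.
By \eqref{fine} and \eqref{mor real}, $\langle|F_A|^6\rangle\lesssim A_0\Lambda S$.  As $\|w_1\|_4\geq\frac12S^{1/4}$, Cauchy--Schwarz gives
$S\lesssim\langle|F_A|^4\rangle\lesssim(X\Lambda S)^{1/2}$, that is,
$$
S\lesssim\Lambda X=M^{3/2}+\frac\Lambda{|n|}S.
$$
If $|n|/\Lambda$ exceeds a suitable absolute constant, the last term can be absorbed.  Otherwise we use \eqref{small n}.
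In either case, $S\lesssim M^{3/2}$.

Since $I$ was arbitrary, every Schwartz solution of degree $n$ obeys $S(u)\lesssim1+M(u)^{3/2}$.  Schwartz functions of degree $n$ are dense
among $L^2_x$ functions of degree $n$.  So by Theorem~\ref{local}, the same bound holds for every maximal-lifespan solution of degree $n$,
and these solutions are global and scatter.  Combining this with the small data estimate proves the upper bound in \eqref{E:main}.

\subsection{The lower bound}

From now on, $M$ denotes the mass of $u$.  Let $\phi$ be a Schwartz function of unit mass that equals $e^{in\vartheta}$ times a real function of $r$,
and let $u(0)=M^{1/2}\phi$.  The virial identity \cite{glassey} states that $V(t):=\int|x|^2|u|^2\,dx$ has constant second derivative
$8\|\nabla u\|_{L^2}^2+4\|u\|_{L^4}^4$.  As $V'(0)=0$,
$$
V(t)=M\bigl[\|x\phi\|_{L^2}^2+\bigl(4\|\nabla\phi\|_{L^2}^2+2M\|\phi\|_{L^4}^4\bigr)t^2\bigr].
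$$
For $\alpha,\gamma>0$ we have $|u|^4\geq2|u|^2(\alpha-\gamma|x|^2)-(\alpha-\gamma|x|^2)_+^2$, and so
$$
\int_{\R^2}|u|^4\,dx\geq2\alpha M-2\gamma V-\frac{\pi\alpha^3}{3\gamma}.
$$
For $\alpha=2M^2/(3\pi V)$ and $\gamma=2M^3/(9\pi V^2)$, the right-hand side equals $4M^3/(9\pi V)$.  Integrating in time, we obtain
$$
S(u)\geq\frac{4M^2}{9\,\|x\phi\|_{L^2}\bigl(4\|\nabla\phi\|_{L^2}^2+2M\|\phi\|_{L^4}^4\bigr)^{1/2}}.
$$
Taking $\phi$ to be a Gaussian proves the lower bound in \eqref{E:main}.

For the last claim of Theorem~\ref{main}, send $M\to\infty$ and then let $|\phi|^2$ approach $\frac2\pi(1-|x|^2)_+$ in $L^2$,
with $\phi$ supported in the punctured unit disk.  Then $\|x\phi\|_{L^2}^2\|\phi\|_{L^4}^4\to\frac4{9\pi}$, which gives the constant $\sqrt{2\pi}/3$.
The proof of Theorem~\ref{main} is complete.

\begin{proof}[Proof of Corollary~\ref{cor}]
The upper bound in (i) follows from $\|u\|_{L^p_tL^r_x}\leq M^{\frac12-\frac2p}S(u)^{\frac1p}$.  For the lower bound, take the Gaussian data above.
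At least half of the mass lies in the disk $|x|^2\leq2V/M$, so H\"older's inequality gives $\|u(t)\|_{L^r_x}\gtrsim M^{1/2}(M/V)^{1/p}$.
It remains to note that $\int_\R M/V\,dt\sim(1+M)^{-1/2}$.

For (ii), the function $u(t,x):=\hbar^{-1}\psi(t/\hbar,x)$ solves \eqref{nls}, with $S(u)=\hbar^{-3}S(\psi)$ and $M(u)=\hbar^{-2}M(\psi)$.
By \eqref{E:main}, $S(u)\lesssim M(u)^{3/2}$, and the powers of $\hbar$ cancel.
\end{proof}

\end{document}
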